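# The Min-Max Level of Repeated Games with Imperfect Monitoring Is Not Computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lowest long-run payoff to which two players can hold a third one in a finite repeated game with signals. Gossner and Tomala gave an entropy formula for this level when the punishers share their information, and the case of general signals has remained open. We prove that no algorithm approximates the level from the description of the game. Hence there is no computable formula for it, and no computable description of the limit set of equilibrium payoffs. The game has no state variable, and the punishers cannot send each other any message. We treat the punishers as two encoders who control the posterior beliefs of a strategic decoder with side information. Keeping these beliefs on target uses up the whole rate of their common resource. This forces their strategies to encode a finite action of a free group, and we conclude with the undecidability theorem behind the refutation of the Aldous–Lyons conjecture.

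## I. Introduction

How low can two players hold a third one when actions are seen only through signals? This number, called the min-max or individually rational level, is the starting point of any folk theorem. Under perfect monitoring it equals the min-max of the one-shot game. With signals it can be smaller, because the punishers may use their past observations to correlate their actions without the knowledge of their opponent. Gossner and Tomala [2] determined the level when the punishers observe each other's actions and their opponent's signal. No characterization has been known for general signals. We show that a computable one does not exist.

### A. Scenario and contributions

Players 1 and 2 choose independent strategies $\sigma_1,\sigma_2$, and player 3 replies with a strategy $\tau$. If $g^n$ denotes his expected average payoff over $n$ stages, the level is

$$v=\lim_{n\to\infty}\ \min_{\sigma_1,\sigma_2}\ \max_{\tau}\ g^n(\sigma_1,\sigma_2,\tau). \tag{1}$$

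Our formulation in terms of beliefs follows the work of Le Treust and Tomala [1] on strategic communication. They replace a strategic decoder by a function of its posterior belief, and show that a code with no spare rate puts this belief on target at most stages. Such a code carries nothing beyond what it was built to carry.

A similar pattern appears here in both directions. An explicit code keeps the beliefs of player 3 on target. Conversely, any strategies that keep them on target have no spare rate, and must therefore reproduce that code. With one encoder, the control of beliefs gives a single-letter formula. With two separate encoders, it can express an undecidable problem.

Three features of the result deserve mention.

1. Three players suffice. This is optimal, since with two players the level is the value of a matrix game.
2. Each punisher's signal is uniformly distributed whatever the actions. Only the correlation between their signals depends on the play.
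3. The action of player 3 affects no signal. The result therefore covers long finite horizons, discounting and the uniform min-max at once.

### B. Related literature

Correlation through past signals was studied by Lehrer [3]. The closest result to ours is the formula of [2], in which the punishers trade stage payoffs against a stock of secret entropy. That formula is analyzed in [4], [5], and related models with limited randomness are solved in [6]. Gossner and Hörner [7] identify the monitoring structures under which the level equals the one-shot min-max for all payoffs. None of these works determines the level for general signals.

On the algorithmic side, the three-player level is NP-hard to compute under perfect monitoring [8], but it is computable. Undecidability is known for models with a hidden state, such as partially observed decision processes [9] and finite-state channels [10], and for network coding [11]. To our knowledge, it has not been shown for repeated games without states.

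We rely on two published theorems. One is the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick [12], [13], which builds on [14]. The other is the theorem of Friedgut, Kalai and Naor [15]. Using a noise test to force a function to copy one coordinate is a standard idea from probabilistically checkable proofs [16]. One of our signals is a noisy inner-product version of the Popescu–Rohrlich box [17], and such boxes were used for commitment in [18]. The bound (9) below is a special case of a theorem of Beigi and Gohari [19].

Section II defines the problem. Section III states the results and sketches the proof. Section IV constructs the game. The proofs are in Appendices A–C.

## II. The punishment problem

### A. Strategies and payoffs

**Definition 1 (Game with signals).** A game consists of finite action sets and finite signal sets for three players, a law of the signal profile for each action profile, and a payoff function $g$ for player 3. All data are rational numbers. At each stage the players act simultaneously, and each one then observes his own signal only. Players have perfect recall and randomize independently.

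Let $v_n=\min_{\sigma_1,\sigma_2}\max_\tau g^n(\sigma_1,\sigma_2,\tau)$. After $n$ stages the punishers can discard the past and start again, so the sequence $nv_n$ is subadditive. By Fekete's lemma, the limit (1) exists and $v=\inf_n v_n$.

### B. Posterior beliefs

A game is *passive* if the law of the signals does not depend on the action of player 3. In such a game, let $\mu_t$ be the conditional law of the punishers' actions at stage $t$, given the past signals of player 3. Define

$$\Psi(\mu)=\max_{a_3}\ \mathbb E_\mu\,[g(a_1,a_2,a_3)].$$

**Lemma 1 (Passive games).** In a passive game,

$$v_n=\min_{\sigma_1,\sigma_2}\ \frac1n\sum_{t=1}^n\mathbb E\,\Psi(\mu_t). \tag{2}$$

Moreover, $v$ is the uniform min-max, and it is the limit of the discounted min-max as the discount factor tends to one.

## III. Characterization

### A. Tests of finite actions

Let $F$ be the free group on a nonempty finite set $S$, with identity $e$. Let $B$ be the set of reduced words of length at most $R$, where $R\ge1$.

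**Definition 2 (Test).** A test consists of $S$, $R$ and a function $r$ from the subsets of $B$ to $[0,1]\cap\mathbb Q$. The *loss* of an action of $F$ on a nonempty finite set $\Omega$ is

$$\frac1{|\Omega|}\sum_{\omega\in\Omega} r\big(\{w\in B: w\omega=\omega\}\big).$$

We write $\ell^\star$ for the infimum of the loss over all finite actions.

A subgroup test in the sense of [12] takes this form when $B$ contains all the words it queries and $r$ is its rejection probability. Its sofic value is then $1-\ell^\star$.

**Theorem A ([12], [13]).** No algorithm takes a test and a rational $\varepsilon>0$ and returns a number within $\varepsilon$ of $\ell^\star$.

### B. Main result

**Theorem 1 (Games simulate tests).** From a test and a rational $\varepsilon\in(0,1)$, one can compute a passive three-player game such that

$$v\le \ell^\star, \tag{3}$$

$$v_n\ge \ell^\star-\varepsilon\qquad\text{for all } n\ge1. \tag{4}$$

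In this game all signal profiles have positive probability, and each punisher's signal is uniform under every action profile.

**Theorem 2 (Main result).** No algorithm takes a three-player game with signals and a rational $\varepsilon>0$ and returns a number within $\varepsilon$ of $v$. This remains true for games with the properties in Theorem 1, integer payoffs and $\varepsilon=1$.

**Corollary 3.** For three-player games with signals:

1. There is no sequence of lower bounds on $v$, computable from the game, that converges to $v$ for every game.
2. There is no computable function $n(G,\varepsilon)$ such that $v_{n(G,\varepsilon)}\le v+\varepsilon$ for every game $G$.
3. The limit, as the discount factor tends to one, of the lowest Nash equilibrium payoff of player 3 cannot be approximated by an algorithm.

In particular, $v$ is not given by nested minima and maxima of computable continuous functions, such as expected payoffs and entropies, over simplices of computable dimension. Adding dummy players extends these statements to any number of players above three.

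**Remark (Scope).** The action sets grow with the test, and the payoffs are not normalized. We make no claim about a fixed accuracy for payoffs in $[0,1]$, or about public monitoring.

### C. Sketch of proof of Theorem 1

At each stage the punishers receive a few weakly correlated source bits, and they can use one *box*. The box returns two bits whose correlation has a sign determined by both punishers' inputs. The payoff of player 3 lets him bet against a list of properties of his posterior belief.

*Achievability (3).* Given a finite action, the punishers attach source bits to its points. Each box records one point together with its neighbours. At a later stage they exhibit the neighbourhood of a new point, together with the outputs of the boxes that recorded it. Every bet is then unprofitable, and player 3 earns exactly the loss of the action.

*Converse (4).* If the bets are unprofitable at most stages, each exhibited bit is nearly a copy of a source bit. Each exhibited list of neighbours must have been recorded in some box, and a box can record only one list. The side information of player 3 forces the punishers to exhibit a new point at almost every stage. Since $n$ stages provide only $n$ boxes, almost no box is left for a second, conflicting list. The recorded lists therefore define permutations of a finite set, up to few errors.

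## IV. A game with binary sources and side information

### A. Actions and signals

Enumerate $\{e\}\cup S\cup S^{-1}$ as $s_1=e,s_2,\dots,s_m$, and let $d=2m-1$. Let $B^+$ be the set of reduced words of length at most $R+1$. The set of *ports* is the disjoint union

$$\Pi=B^+\ \sqcup\ \big(B\times\{1,\dots,m\}\big).$$

For $w\in B$, define two lists of $d$ ports:

$$\mathsf L_w=\big(s_1w,\dots,s_mw,\ (w,1),\dots,(w,m-1)\big),$$

$$\mathsf R_w=\big((w,1),\dots,(w,m),\ (w,2),\dots,(w,m)\big).$$

For $a,b\in\{\pm1\}^d$, let $\Gamma(a,b)=(-1)^{|\{k:\,a_k=b_k=-1\}|}$.

Player 1 chooses $(a,x,f)$ and player 2 chooses $(b,y,h)$, both in $\{\pm1\}^d\times\{\pm1\}^\Pi\times\{\pm1\}^B$. We write $x[\mathsf L_w]$ and $y[\mathsf R_w]$ for the vectors read along the two lists.

The signals consist of the following $\pm1$-valued blocks, which are independent given the actions. The parameters $\rho,\rho',\eta$ are fixed in Section IV-C.

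- *Sources.* For $j=0,\dots,m$, player 1 observes $X^j$ and player 2 observes $Y^j$. Both bits are uniform, and $\mathbb E[X^jY^j]=\rho$.
- *Box.* Player 1 observes $K$ and player 2 observes $M$. Both bits are uniform, and $\mathbb E[KM]=\rho'\,\Gamma(a,b)$.
- *Side information.* Player 3 observes $Z$, which is $x_e$ multiplied by an independent sign of mean $\eta$.

### B. Best reply of player 3

A *bet* is the zero function or one of the following functions of the punishers' actions.

| | Bet | Range |
|---|---|---|
| (B1) | $\pm x_p-\eta$ | $p\in\Pi$ |
| (B2) | $\rho-x_py_p$ | $p\in\Pi$ |
| (B3) | $\pm x_{(w,j)}\,x_p$ | $p\ne(w,j)$, with $p=(w,j')$ or $p=s_{j'}w$ |
| (B4) | $-x_wx_e$ | $w\in B$ |
| (B5) | $\pm f_w\,\mathbf 1\{x=\xi\}$ | $w\in B$, $\xi\in\{\pm1\}^\Pi$ |
| (B6) | $\rho'-f_wh_w\,\Gamma(x[\mathsf L_w],y[\mathsf R_w])$ | $w\in B$ |
| (B7) | $\pm x_e$ | |

Player 3 chooses a bet $\varphi$ and a set $A\subseteq B$. His payoff is $\Lambda\varphi+\psi_A$, where

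$$\psi_A=r(A)-\sum_{w\in A}(1-x_wx_e)-\sum_{w\in B\setminus A}x_wx_e .$$

The game is passive, and

$$\Psi(\mu)=\Lambda\,\Phi(\mu)+\Theta(\mu),\qquad \Phi(\mu)=\max_\varphi\mathbb E_\mu\varphi,\qquad \Theta(\mu)=\max_A\mathbb E_\mu\psi_A. \tag{5}$$

The zero bet gives $\Phi\ge0$, and the choice $A=\emptyset$ gives $\Theta\ge-|B|$. The target beliefs are those for which $\Phi=0$.

### C. Choice of the parameters

Set

$$\rho=\frac{4^{-d}}{100},\qquad \rho'=\frac{9\rho}{10},\qquad \kappa=\min\Big\{\frac{\rho}{1000},\frac{\varepsilon}{4|B|}\Big\},\qquad \gamma=\frac{\varepsilon}{2+4|B|}.$$

Let $C_0$ be the absolute constant of Lemma 3 below. Choose a rational $\eta>0$ such that

$$2^{|\Pi|}\eta\le\frac{\rho}{1000},\qquad C_0|\Pi|\sqrt{\eta/\rho}\le\kappa. \tag{6}$$

Finally, set $\delta=\eta/4$ and $\Lambda=(1+|B|)/(\gamma\delta)$. All these numbers are computable from the test and $\varepsilon$. The signal properties stated in Theorem 1 hold by construction.

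## Appendix A. Proofs of Lemma 1, Theorem 2 and Corollary 3

*Proof of Lemma 1.* The actions of player 3 influence neither the punishers' play nor his own information. His expected payoff at stage $t$ is therefore at most $\mathbb E\Psi(\mu_t)$, with equality for the myopic best reply. This proves (2).

Against any pair of strategies, the myopic reply earns at least $v_T\ge v$ over every horizon $T$. Conversely, by repeating an optimal $n$-stage pair, the punishers hold him to $v_n+O(n/T)$ over horizon $T$. Thus $v$ is the uniform min-max. A discounted payoff is a convex combination of finite-horizon averages, whose weights move to long horizons as the discount factor tends to one. The last claim follows. ∎

*Proof of Theorem 2.* By Theorem 1, $|v-\ell^\star|\le\varepsilon$. An algorithm approximating $v$ would therefore approximate $\ell^\star$, contrary to Theorem A. Multiplying the payoffs by a large multiple of their common denominator gives the version with integer payoffs. ∎

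*Proof of Corollary 3.* Each $v_n$ can be approximated to any accuracy by a grid search over behaviour strategies. Since $v=\inf_nv_n$, the objects in items 1 and 2 would each yield an algorithm approximating $v$.

For item 3, give both punishers the payoff zero. Any pair $(\sigma_1,\sigma_2)$ together with a best reply is then an equilibrium. The lowest equilibrium payoff of player 3 is thus his discounted min-max, and Lemma 1 applies. ∎

## Appendix B. Achievability proof of Theorem 1

Fix an action of $F$ on a finite set $\Omega$. Divide time into blocks of $|\Omega|$ stages, and index the stages of each block by the points of $\Omega$. For every $k\ge1$, the punishers carry out the following three steps. They use disjoint parts of the actions and signals, so different values of $k$ can overlap in time.

- *Block $k$.* Let $(X^j_\omega,Y^j_\omega)$, for $0\le j\le m$, be the source pairs received at stage $\omega$.

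- *Block $k+1$.* At stage $\omega$, the box inputs are
$$a=\big(X^0_{s_1\omega},\dots,X^0_{s_m\omega},\,X^1_\omega,\dots,X^{m-1}_\omega\big),\qquad b=\big(Y^1_\omega,\dots,Y^m_\omega,\,Y^2_\omega,\dots,Y^m_\omega\big).$$
Let $(K_\omega,M_\omega)$ be the box outputs.

- *Block $k+2$.* At stage $\omega$, player 1 plays
$$x_w=X^0_{w\omega},\qquad x_{(w,j)}=X^j_{w\omega},\qquad f_w=K_{w\omega}.$$
Player 2 plays $y$ and $h$ in the same way, with $Y$ and $M$.

Action components left unspecified in the first two blocks are set to $1$.

*Control of the posterior beliefs.* Consider stage $\omega$ of block $k+2$. Player 3 has seen at most one noisy copy of each bit $X^0_{\omega'}$, and no copy of $X^0_\omega$ or of any $X^j_{\omega'}$ with $j\ge1$. Under his belief $\mu$, the source bits of player 1 are therefore independent, with means in $[-\eta,\eta]$. The bits of which he has seen no copy have mean zero.

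It follows that (B1), (B3) and (B7) have nonpositive expectation. Moreover, with $A_\omega=\{w\in B:w\omega=\omega\}$,

$$\mathbb E_\mu[x_wx_e]=\mathbf 1\{w\in A_\omega\}. \tag{7}$$

This settles (B4).

The signals of player 3 depend only on the bits $X$ and on his own noise. Each product $X^j_{\omega'}Y^j_{\omega'}$ and each output $K_{\omega'}$ is independent of these variables. Hence (B2) and (B5) have expectation zero.

Finally, $x[\mathsf L_w]$ and $y[\mathsf R_w]$ are exactly the inputs of the box that produced $(f_w,h_w)$. Hence (B6) has expectation zero, and $\Phi(\mu)=0$.

By (7), $\mathbb E_\mu\psi_A=r(A)-|A\,\triangle\,A_\omega|$. Since $r$ takes values in $[0,1]$, the maximum over $A$ is $r(A_\omega)$. From the third block on, the average payoff of player 3 in each block is therefore the loss of the action. Taking the infimum over actions proves (3). ∎

## Appendix C. Converse proof of Theorem 1

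Fix $n$ and $(\sigma_1,\sigma_2)$. Since $\ell^\star\le1$, we may assume that the average in (2) is at most $1$. By (5),

$$\frac1n\sum_{t=1}^n\mathbb E\,\Phi(\mu_t)\le\frac{1+|B|}{\Lambda}=\gamma\delta.$$

Call a stage $t$ *good* if $\mathbb E\,\Phi(\mu_t)\le\delta$, and let $\mathcal G$ be the set of good stages. Markov's inequality gives $|\mathcal G|\ge(1-\gamma)n$. At a good stage, every bet has unconditional expectation at most $\delta$.

### A. Correlation between the punishers

The source pairs do not depend on the actions, so we may draw them before play starts. Denote them by $(X_i,Y_i)$, for $i\in\mathcal I=\{1,\dots,n\}\times\{0,\dots,m\}$. Let $\zeta_1,\zeta_2$ be independent seeds carrying all the private randomization. The *data* of the two punishers are

$$D_1=(\zeta_1,X,K_1,\dots,K_n),\qquad D_2=(\zeta_2,Y,M_1,\dots,M_n).$$

Norms of functions are $L^2$ norms. For $T\subseteq\mathcal I$, write $X_T=\prod_{i\in T}X_i$, and similarly $Y_T$. For square-integrable functions $P(D_1)$ and $Q(D_2)$, set

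$$\hat P(T)=\mathbb E[PX_T],\qquad \alpha_u(P)=\mathbb E[PK_u\mid\zeta_1,X,K_1,\dots,K_{u-1}].$$

Define $\hat Q(T)$ and $\beta_u(Q)$ in the same way from $D_2$.

**Lemma 2.** We have $\sum_T\hat P(T)^2+\sum_u\|\alpha_u(P)\|^2\le\|P\|^2$, and likewise for $Q$. Moreover,

$$\mathbb E[PQ]=\sum_T\rho^{|T|}\hat P(T)\hat Q(T)+\rho'\sum_{u=1}^n\mathbb E\big[\Gamma(a_u,b_u)\,\alpha_u(P)\,\beta_u(Q)\big], \tag{8}$$

$$|\mathrm{Cov}(P,Q)|\le\rho\,\|P\|\,\|Q\|. \tag{9}$$

*Proof.* Condition on both seeds, all the source pairs and the box outputs before stage $u$. Then $K_u$ and $M_u$ are uniform, and their product has mean $\rho'\Gamma(a_u,b_u)$. In particular, we have the orthogonal martingale expansions

$$P=\mathbb E[P\mid\zeta_1,X]+\sum_uK_u\alpha_u(P),\qquad Q=\mathbb E[Q\mid\zeta_2,Y]+\sum_uM_u\beta_u(Q).$$

This gives the first claim.

In the product $PQ$, a term that mixes two different times has mean zero, by conditioning just before the later time. The terms with equal times give the second sum in (8). Averaging over the independent seeds and using $\mathbb E[X_TY_{T'}]=\rho^{|T|}\mathbf 1\{T=T'\}$ gives the first sum. The term $T=\emptyset$ equals $\mathbb E P\,\mathbb E Q$, so (9) follows from the Cauchy–Schwarz inequality. ∎

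### B. Each port copies a source bit

We use the following theorem [15]. There is an absolute constant $C$ with this property. If a $\pm1$-valued function of independent uniform bits has degree-one Fourier weight at least $1-\theta$, then it agrees with one of the bits, or with its negative, with probability at least $1-C\theta$.

**Lemma 3.** There is an absolute constant $C_0$ such that the following holds at each good stage $t$. There are indices $i_p=i_p(t)\in\mathcal I$ and signs $c_p$ for which $\tilde x_p=c_pX_{i_p}$ and $\tilde y_p=c_pY_{i_p}$ satisfy

$$\mathbb P\big((x,y)\ne(\tilde x,\tilde y)\big)\le C_0|\Pi|\sqrt{\eta/\rho}\le\kappa. \tag{10}$$

*Proof.* Fix a port $p$. Let $\hat x,\hat y\in\mathbb R^{\mathcal I}$ have coordinates $\mathbb E[x_pX_i]$ and $\mathbb E[y_pY_i]$, and let $c=\langle\hat x,\hat y\rangle$. Then

$$\rho-\eta-2\delta\ \le\ \mathrm{Cov}(x_p,y_p)\ \le\ \rho c+\rho'\sqrt{(1-|\hat x|^2)(1-|\hat y|^2)}\ \le\ \rho c+\rho'(1-c).$$

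The first inequality follows from (B1) and (B2). The second follows from (8), the bound $\rho^2\le\rho'$ and the Cauchy–Schwarz inequality. The third follows from the inequality of arithmetic and geometric means.

Hence $c\ge1-\theta$, where $\theta=15\eta/\rho<1$. Since $|\hat x|,|\hat y|\le1$, we obtain $|\hat x|^2\ge1-2\theta$ and $|\hat x-\hat y|^2\le2\theta$.

Let $L=\sum_i\hat x_iX_i$, so that $\mathbb E(x_p-L)^2\le2\theta$. The sign of $L$ is a closest $\pm1$ value to $L$, so $\mathbb E(\mathrm{sgn}L-L)^2\le2\theta$. Thus $\mathrm{sgn}L$ has degree-one weight at least $1-2\theta$. Also $\mathbb P(x_p\neq\mathrm{sgn}L)\le2\theta$, because $|x_p-L|\ge1$ on that event.

By [15], there are $i_p$ and $c_p$ with $\mathbb P(x_p\ne c_pX_{i_p})=O(\theta)$. Then $c_p\hat y_{i_p}\ge1-O(\theta)-\sqrt{2\theta}$, which means that $\mathbb P(y_p\ne c_pY_{i_p})=O(\sqrt\theta)$. A union bound over the ports and (6) give (10). ∎

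For a good stage $t$ and $w\in B$, write $\nu_j=i_{s_jw}(t)$ and $z_j=i_{(w,j)}(t)$. Define

$$\mathrm{star}(t,w)=(\nu_1,\dots,\nu_m).$$

With $\mathbf e_i$ denoting the unit vectors of $\mathbb F_2^{\mathcal I}$, define also the matrix

$$H(t,w)=\sum_{j=1}^m\mathbf e_{\nu_j}\mathbf e_{z_j}^{\top}+\sum_{j=1}^{m-1}\mathbf e_{z_j}\mathbf e_{z_{j+1}}^{\top}\qquad\text{over }\mathbb F_2.$$

Its $d$ terms pair the entries of $\mathsf L_w$ with those of $\mathsf R_w$.

**Lemma 4.** The matrix $H(t,w)$ is nonzero, and it determines $\mathrm{star}(t,w)$.

*Proof.* If two ports have the same index, (10) gives $|\mathbb E[x_px_{p'}]|\ge1-2\kappa>\delta$. By (B3), the indices $z_j$ are therefore distinct from each other and from every $\nu_{j'}$.

The nonzero columns of $H(t,w)$ are thus $z_1,\dots,z_m$. Column $z_1$ equals $\mathbf e_{\nu_1}$, and it is the only column of weight one. For $j<m$, column $z_{j+1}$ equals $\mathbf e_{\nu_{j+1}}+\mathbf e_{z_j}$, and it is the only column with a $1$ in row $z_j$. We can therefore read off $z_1,\nu_1,z_2,\nu_2,\dots$ in turn. ∎

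### C. Each box records at most one star

Consider a function $N(D_1,D_2)$ with values $\pm1$ that depends on each punisher's data through a variable taking at most $4^d$ values. Let $\mathbb E^\otimes$ denote expectation when $D_1$ and $D_2$ are independent, with their actual marginal laws. Let

$$\|N\|_{\rm op}=\sup\big\{|\mathbb E^\otimes[NPQ]|:\ \|P\|,\|Q\|\le1\big\}.$$

Split $P$ and $Q$ according to the values of the two variables, apply (9) to each pair of pieces, and use the Cauchy–Schwarz inequality. Since $4^d\rho=0.01$, this gives

$$|\mathbb E[NPQ]|\le(\|N\|_{\rm op}+0.01)\,\|P\|\,\|Q\|. \tag{11}$$

Now take four independent variables $D_1,D_1',D_2,D_2'$ with these marginal laws, and set

$$N^\square=N(D_1,D_2)\,N(D_1,D_2')\,N(D_1',D_2)\,N(D_1',D_2').$$

The mean of $N^\square$ is the sum of the fourth powers of the singular values of the kernel $N$. Hence

$$\|N\|_{\rm op}^4\le\mathbb E\,N^\square. \tag{12}$$

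Let $\Delta\in\mathbb F_2^{\mathcal I}$ mark the source bits on which $D_1$ and $D_1'$ differ, and define $\Delta'$ from $D_2,D_2'$ in the same way. These vectors are independent and uniform. For every nonzero matrix $H$ over $\mathbb F_2$,

$$\mathbb E\,(-1)^{\Delta^\top H\Delta'}=2^{-\mathrm{rank}H}\le\tfrac12. \tag{13}$$

**Lemma 5.** The tuples $\mathrm{star}(t,w)$, for $t\in\mathcal G$ and $w\in B$, take at most $n$ distinct values.

*Proof.* Fix $t\in\mathcal G$ and $w\in B$. Write $H=H(t,w)$, and set

$$N_0=\Gamma(\tilde x[\mathsf L_w],\tilde y[\mathsf R_w]),\qquad \Gamma_u=\Gamma(a_u,b_u).$$

The function $\Gamma$ is multiplicative in each argument, so the signs $c_p$ cancel in $N_0^\square$ and

$$N_0^\square=(-1)^{\Delta^\top H\Delta'}. \tag{14}$$

Lemma 4, (12) and (13) give $\|N_0\|_{\rm op}\le2^{-1/4}$.

*Step 1: centring.* Let $I=\{i_p(t):p\in\Pi\}$. The vector $\tilde x$ carries the same information as $(X_i)_{i\in I}$. By (B5) and (10),

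$$\mathbb E\big|\mathbb E[f_w\mid\tilde x]\big|=\sum_\xi\big|\mathbb E[f_w\mathbf 1\{\tilde x=\xi\}]\big|\le2^{|\Pi|}\delta+2\kappa.$$

Let $\bar f=f_w-\mathbb E[f_w\mid\tilde x]$, so that $\|\bar f\|\le1$. Then (B6), (10) and the choice of the parameters yield

$$\mathbb E[N_0\,\bar f\,h_w]\ge\rho'-\delta-2^{|\Pi|}\delta-4\kappa\ge0.99\,\rho'. \tag{15}$$

*Step 2: expansion.* Write

$$\mathbb E[\bar f\mid X]=\sum_{T\subseteq\mathcal I\setminus I}P_TX_T,\qquad \mathbb E[h_w\mid Y]=\sum_{T\subseteq\mathcal I\setminus I}Q_TY_T,$$

where $P_T$ depends on $(X_i)_{i\in I}$ and $Q_T$ depends on $(Y_i)_{i\in I}$. The centring gives $P_\emptyset=0$. Put $\alpha_u=\alpha_u(\bar f)$ and $\beta_u=\beta_u(h_w)$.

The kernel $N_0$ depends only on the source pairs indexed by $I$. Multiplying it by the two martingale expansions and arguing as in Lemma 2, we obtain

$$\mathbb E[N_0\,\bar f\,h_w]=\sum_{\emptyset\ne T\subseteq\mathcal I\setminus I}\rho^{|T|}\,\mathbb E[N_0P_TQ_T]+\rho'\sum_{u=1}^n\mathbb E[N_0\Gamma_u\,\alpha_u\beta_u].$$

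By orthogonality, $\sum_T\|P_T\|^2+\sum_u\|\alpha_u\|^2\le1$, and the same bound holds for the $Q_T$ and $\beta_u$. We apply (11) to each term and then the Cauchy–Schwarz inequality:

$$\mathbb E[N_0\,\bar f\,h_w]\le\max\Big\{\rho\,(2^{-1/4}+0.01),\ \ \rho'\big(\max_u\|N_0\Gamma_u\|_{\rm op}+0.01\big)\Big\}.$$

The first entry is smaller than $0.86\rho$, whereas $0.99\rho'=0.891\rho$. By (15), some stage $u$ satisfies $\|N_0\Gamma_u\|_{\rm op}\ge0.98$.

*Step 3: counting.* For this stage $u$, (12) gives $\mathbb E[N_0^\square\,\Gamma_u^\square]\ge0.98^4>0.92$. With (14), this implies

$$\mathbb P\Big(\Gamma_u^\square=(-1)^{\Delta^\top H\Delta'}\Big)>0.96. \tag{16}$$

The variable $\Gamma_u^\square$ does not depend on $(t,w)$. If two matrices $H\ne H'$ satisfied (16) for the same $u$, then $\Delta^\top(H+H')\Delta'$ would vanish with probability above $0.92$. By (13), this probability is at most $3/4$.

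Each of the $n$ stages therefore accounts for at most one matrix. Lemma 4 completes the proof. ∎

### D. The beliefs of player 3 exhaust the boxes

**Lemma 6.** The map $t\mapsto i_e(t)$ is injective on $\mathcal G$.

*Proof.* Suppose that $t'<t$ are good and that $i_e(t')=i_e(t)$. By (10), $|\mathbb E[x_e(t)x_e(t')]|\ge1-4\kappa>1/2$. The noise in $Z_{t'}$ is independent of the punishers' play. Using (B7),

$$\mathbb E\,\Phi(\mu_t)\ \ge\ \mathbb E\big|\mathbb E[x_e(t)\mid Z_1,\dots,Z_{t-1}]\big|\ \ge\ \big|\mathbb E[x_e(t)Z_{t'}]\big|\ >\ \frac\eta2\ >\ \delta.$$

This contradicts $t\in\mathcal G$. ∎

Call a tuple a *root star* if it equals $\mathrm{star}(t,e)$ for some $t\in\mathcal G$. By Lemma 6 there are exactly $|\mathcal G|$ root stars, and each one is determined by its first entry. By Lemma 5, at most $n-|\mathcal G|\le\gamma n$ other stars occur.

Call a good stage $t$ *clean* if $\mathrm{star}(t,w)$ is a root star for every $w\in B$.

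**Lemma 7.** At most $|B|\gamma n$ good stages are not clean.

*Proof.* For $w\in B\setminus\{e\}$, let $\mathcal G_w$ be the set of good stages $t$ such that $\mathrm{star}(t,w')$ is a root star for every proper suffix $w'$ of $w$.

Write $w=sw'$ in reduced form, with $s\in S\cup S^{-1}$. The entry of $\mathrm{star}(t,w)$ that corresponds to $s^{-1}$ is $i_{w'}(t)$. For $t\in\mathcal G_w$, this entry determines the root star $\mathrm{star}(t,w')$. Repeating the argument along the suffixes, we recover $\mathrm{star}(t,e)$, and hence $t$.

So $t\mapsto\mathrm{star}(t,w)$ is injective on $\mathcal G_w$, and its value fails to be a root star for at most $\gamma n$ stages of $\mathcal G_w$. A good stage that is not clean is one of these stages for some $w$: take a shortest word whose star is not a root star. Summing over $w$ proves the lemma. ∎

### E. Construction of a finite action

Let $\Omega=\{i_e(t):t\in\mathcal G\}$. For $s\in S\cup S^{-1}$, define $\phi_s:\Omega\to\mathcal I$ by $\phi_s(i_e(t))=i_s(t)$. This is well defined by Lemma 6. At a clean stage,

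$$i_w\in\Omega\quad\text{and}\quad\phi_s(i_w)=i_{sw}\qquad\text{for all }w\in B,\ s\in S\cup S^{-1}. \tag{17}$$

For $s\in S$, the map $\phi_s$ is injective on the set

$$\Omega_s=\{\omega\in\Omega:\ \phi_s(\omega)\in\Omega,\ \ \phi_{s^{-1}}(\phi_s(\omega))=\omega\}.$$

Extend its restriction to $\Omega_s$ to a permutation $\pi_s$ of $\Omega$. These permutations define an action of $F$ on $\Omega$.

Let $t$ be clean, let $s\in S$, and suppose that $w$ and $sw$ both lie in $B$. By (17), $i_w\in\Omega_s$ and $\pi_s(i_w)=i_{sw}$. Read backwards, this identity also handles the letter $s^{-1}$. By induction on the length of $w$, we get $i_w(t)=w\cdot i_e(t)$ for all $w\in B$.

For $t\in\mathcal G$, let $A_t=\{w\in B:i_w(t)=i_e(t)\}$. When $t$ is clean, $A_t$ is the set of words of $B$ that fix the point $i_e(t)$. The loss of our action is at least $\ell^\star$, so Lemmas 6 and 7 give

$$\sum_{t\in\mathcal G}r(A_t)\ \ge\ |\mathcal G|\,\ell^\star-|B|\gamma n\ \ge\ n\big(\ell^\star-(1+|B|)\gamma\big). \tag{18}$$

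It remains to bound the payoff at a good stage $t$.

- If $w\notin A_t$, then $|\mathbb E[x_wx_e]|\le2\kappa$ by (10).
- If $w\in A_t$, then $c_w=c_e$, since otherwise (B4) would have expectation at least $1-2\kappa>\delta$. Hence $\mathbb E[x_wx_e]\ge1-2\kappa$.

It follows that

$$\mathbb E\,\Psi(\mu_t)\ \ge\ \mathbb E\,\psi_{A_t}\ \ge\ r(A_t)-2\kappa|B|.$$

At each of the remaining stages, of which there are at most $\gamma n$, we have $\Psi\ge-|B|$. Together with (18), this gives

$$\frac1n\sum_{t=1}^n\mathbb E\,\Psi(\mu_t)\ \ge\ \ell^\star-(1+2|B|)\gamma-2\kappa|B|\ \ge\ \ell^\star-\varepsilon.$$

By (2), this proves (4) and completes the proof of Theorem 1. ∎
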